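\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Hom}{\opname{Hom}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\thick}{\opname{thick}}
\newcommand{\coh}{\opname{coh}}
\newcommand{\Filt}{\opname{Filt}}
\newcommand{\OSpec}{\opname{OSpec}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\cg}{{\mathcal G}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\co}{{\mathcal O}}
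\newcommand{\cR}{{\mathcal R}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cx}{{\mathcal X}}
\newcommand{\cy}{{\mathcal Y}}
\newcommand{\sG}{{\mathsf G}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\title[Gaps in Orlov spectra]{The absence of gaps in Orlov spectra of normal projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Orlov spectrum of a triangulated category is the set of generation times of its generators. We prove that for an Ext-finite algebraic triangulated category an infinite Orlov spectrum has no gaps. From a more general form of this result we deduce that, in characteristic zero, the Orlov spectrum of $\cd^b(\coh X)$ is an interval of integers for every normal projective variety $X$. This answers a question of Orlov for these varieties, smooth or not.
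\end{abstract}

\maketitle

\section{Introduction}

The dimension of a triangulated category was defined by Rouquier \cite{Rouquier08}, following Bondal and Van den Bergh \cite{BV03}. It is the least number of cones needed to build the category from one object. Orlov \cite{Orlov09} proposed to record this number for every generator, and the resulting set is now called the Orlov spectrum. He computed it for smooth affine curves and for $\mathbb P^1$. He also asked whether the spectrum of $\cd^b(X)=\cd^b(\coh X)$ is an interval of integers when $X$ is a quasi-projective scheme, possibly assumed smooth \cite[Question 13]{Orlov09}.

Ballard, Favero and Katzarkov \cite{BFK12} computed the spectrum of an elliptic curve and found gaps in the spectra of singularity categories of type $A$. They bounded the gaps in certain ranges by means of mutations, and conjectured that the gaps of a smooth variety are bounded by the dimensions of its semi-orthogonal components. This led to a programme for detecting irrationality by gaps, see \cite{BFK12,IKP14}. We show that there are no gaps.

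\begin{theorem*}[\ref{thm:varieties}]
Let $X$ be a projective variety whose singular locus has codimension at least $2$. Assume that $\dim X\geq 2$ or that $X$ is a curve of genus at least $2$. Then the Orlov spectrum of $\cd^b(X)$ is $\{d,d+1,d+2,\ldots\}$, where $d$ is the Rouquier dimension of $\cd^b(X)$.
\end{theorem*}

The proof does not require knowing $d$. Adding the known cases of small genus gives the following answer to Orlov's question.

\begin{corollary*}[\ref{cor:interval}]
In characteristic zero, the Orlov spectrum of every normal projective variety is an interval of integers.
\end{corollary*}

So the conjectured bound \cite[Conjecture 1.11]{BFK12} holds for smooth projective varieties, but the gaps of $\cd^b(X)$ cannot distinguish a cubic fourfold, say, from a rational variety. We do not settle Orlov's question for non-projective varieties or for varieties which are singular in codimension one.

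The theorem rests on a general principle, Theorem~\ref{thm:no-gaps}. For an Ext-finite algebraic triangulated category it says that one generator of generation time $t$ forces every integer between the dimension and roughly $\sqrt{t/3}$ into the spectrum.

The method has a parallel in the comparison of two notions of discreteness by Yao and Yang \cite{YY18}. They replace an object by a brutal truncation of its resolution, and show that a sufficiently long truncation remembers the object \cite[Proposition 4.7]{YY18}. By reordering a double filtration \cite[Lemma 3.12]{YY18}, they then control the truncations of infinitely many objects by those of finitely many factors. Our proof has two similar steps, with an arbitrary generator in place of a silting object. This requires bar resolutions instead of minimal ones, and a truncation in the shape of a staircase. Brutal truncations in their usual form reappear when we treat singularities. The relation between the bar filtration and generation time has been studied by Katzarkov and Kerr \cite{KK13}.

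Section~\ref{s:prelim} fixes notation and collects some factorisation lemmas. Section~\ref{s:bar} introduces truncated bar resolutions and approximating classes. The general principle is proved in Section~\ref{s:nogaps} and applied to varieties in Section~\ref{s:varieties}.

The ground field $k$ is algebraically closed, of any characteristic unless stated otherwise. Varieties are integral, and shift functors are written $\Sigma$.

\section{Preliminaries}\label{s:prelim}

This section recalls Orlov spectra and dg modules, together with some standard arguments in the form in which we need them.

\subsection{Triangulated categories}
Let $\ct$ be a triangulated $k$-category. For classes of objects $\cx$ and $\cy$, we write $\cx\ast\cy$ for the class of objects $E$ admitting a triangle $X\to E\to Y\to\Sigma X$ with $X\in\cx$ and $Y\in\cy$. Let $\gen{\cx}_1$ be the closure of $\cx$ under shifts, finite direct sums and direct summands. Let $\gen{\cx}_n$ consist of the direct summands of objects of $\gen{\cx}_1\ast\cdots\ast\gen{\cx}_1$, with $n$ factors, and put $\gen{\cx}_0=0$. Then (see \cite[Section 2.2]{BV03})
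\[
\gen{\cx}_m\ast\gen{\cx}_n\subseteq\gen{\cx}_{m+n},\qquad
\gen{\gen{\cx}_m}_n\subseteq\gen{\cx}_{mn},\qquad
\thick(\cx)=\bigcup_n\gen{\cx}_n.
\]
The classes $\gen{\cx}_n$ do not change when $\ct$ is replaced by $\ct^{\mathrm{op}}$. A morphism \emph{factors through} a class if it factors through one of its objects.

\begin{lemma}\label{lem:factor}
Let $f\colon Y_0\to Y_1$ and $g\colon Y_1\to Y_2$ be morphisms, and let $Y'\xrightarrow{i}Y_1\xrightarrow{p}Y''\to\Sigma Y'$ be a triangle. If $gi$ factors through $C'$ and $pf$ factors through $C''$, then $gf$ factors through $C'\ast C''$.
\end{lemma}
\begin{proof}
Let $P$ be the homotopy pullback of $p$ and $C''\to Y''$, with projection $\pi\colon P\to Y_1$ (see \cite[Section 1.4]{Neeman01}). Then $f$ factors through $\pi$, and there is a triangle $Y'\xrightarrow{i'}P\to C''\to\Sigma Y'$ with $\pi i'=i$. Since $g\pi i'$ factors through $C'$, the morphism $g\pi$ factors through the homotopy pushout of $i'$ and $Y'\to C'$. This pushout lies in $C'\ast C''$.
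\end{proof}

\subsection{Orlov spectra}
The \emph{generation time} of $G\in\ct$ is the least $t\geq0$ with $\gen{G}_{t+1}=\ct$, if there is one. The \emph{Orlov spectrum} $\OSpec\ct$ is the set of all generation times. Its minimum is the \emph{Rouquier dimension} $\dim\ct$. For every variety $X$ the dimension of $\cd^b(X)$ is finite \cite[Theorem 7.38]{Rouquier08}.

\subsection{Dg modules}\label{ss:dg}
We call $\ct$ \emph{algebraic} if it is triangle equivalent to $H^0(\ca)$ for a small pretriangulated dg $k$-category $\ca$, see \cite{Keller06}. The category $\cd^b(X)$ and its opposite are algebraic.

Assume that $\ct=H^0(\ca)$. By the Yoneda embedding we regard $\ct$ as a strictly full triangulated subcategory of the derived category $\cd(\ca)$ of right dg $\ca$-modules. For $G\in\ca$ and a dg module $F$ we have $\Hom_{\cd(\ca)}(G,\Sigma^iF)=H^i(F(G))$. In particular, the objects of $\ct$ are compact in $\cd(\ca)$.

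An \emph{$n$-filtered} dg module is a dg module $F$ with dg submodules $0=F_0\subseteq\cdots\subseteq F_n=F$. Its \emph{layers} are the quotients $F_j/F_{j-1}$. If $Q_1,\ldots,Q_n\in\ca$, then every object of $Q_1\ast\cdots\ast Q_n$ is isomorphic in $\cd(\ca)$ to an $n$-filtered dg module with layers $Q_j$. Indeed, one takes for $F_j$ the mapping cone of a chain map $\Sigma^{-1}Q_j\to F_{j-1}$. With this choice $F_j=Q_1\oplus\cdots\oplus Q_j$ as a graded module.

Let $\sG$ be a set of objects of $\ca$. A morphism $F\to F'$ in $\cd(\ca)$ is a \emph{$\sG$-ghost} if $H^*(F(G))\to H^*(F'(G))$ is zero for all $G\in\sG$. A $\sG$-ghost annihilates every morphism to $F$ from a coproduct of shifts of objects of $\sG$. The following is Kelly's ghost lemma, see \cite[Section 2]{BFK12}.

\begin{lemma}\label{lem:ghost}
A composite $F\to F'$ of $q$ $\sG$-ghosts annihilates every morphism $Q\to F$ with $Q\in\gen{\sG}_q$.
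\end{lemma}

Part (a) of the next lemma is due to Bondal and Van den Bergh \cite[Section 2.2]{BV03}.

\begin{lemma}\label{lem:filtered}
Let $\cx$ be a class of objects of $\ct$.
\begin{itemize}
\item[(a)] Let $W$ be an $n$-filtered dg module whose layers are isomorphic in $\cd(\ca)$ to coproducts of shifts of objects of $\cx$. Then every morphism $g\colon C\to W$ with $C\in\ct$ factors through $\gen{\cx}_n$.
\item[(b)] Let $W^0\to W^1\to\cdots\to W^n$ be filtration-preserving maps of $n$-filtered dg modules. If all induced maps on layers factor through $\gen{\cx}_1$ in $\cd(\ca)$, then the composite $W^0\to W^n$ factors through $\gen{\cx}_n$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $n$, the case $n=0$ being trivial.

(a) By compactness, the composite $C\to W\to W/W_{n-1}$ factors through a morphism $p\colon C\to C''$ with $C''\in\gen{\cx}_1$. Complete $p$ to a triangle $C'\xrightarrow{i}C\xrightarrow{p}C''\to\Sigma C'$ in $\ct$. Then $gi$ factors through $W_{n-1}$, and hence through $\gen{\cx}_{n-1}$. Apply Lemma~\ref{lem:factor} with $f=\id_C$.

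(b) The map $W^0\to W^1/W^1_{n-1}$ factors through $\gen{\cx}_1$ by assumption. The map $W^1_{n-1}\to W^n$ factors through $\gen{\cx}_{n-1}$ by induction. Apply Lemma~\ref{lem:factor} with $Y_1=W^1$.
\end{proof}

\section{Bar resolutions and approximating classes}\label{s:bar}

Let $\ct=H^0(\ca)$ be algebraic. Here we recall bar resolutions, whose truncations are functorial but usually lie outside $\ct$. We then give a condition under which the maps between these truncations factor through $\ct$.

\subsection{Truncated bar resolutions}
Let $\sG$ be a finite set of objects of $\ca$. For a dg module $F$, let
\[
\BB^{\sG}F=F\oplus\bigoplus_{a\geq1}\ \bigoplus_{G_1,\ldots,G_a\in\sG}
\Sigma^a\bigl(F(G_1)\otimes\ca(G_2,G_1)\otimes\cdots\otimes\ca(G_a,G_{a-1})\otimes\ca(-,G_a)\bigr)
\]
be the augmented bar complex, with tensor products over $k$. Its differential is the sum of the internal differential and the usual signed sum of the maps which compose two adjacent factors. We call $a$ the \emph{bar degree} and give $F$ bar degree $0$. Let $\BB^\sG_aF$ be the dg submodule of elements of bar degree at most $a$. Thus $\BB_0^\sG F=F$, and $\Sigma^{-1}(\BB^\sG_aF/F)$ is the brutal truncation of the bar resolution after $a$ terms.

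We use the following standard properties.
\begin{itemize}
\item[(B1)] The functors $\BB^\sG_a$ are exact, commute with $\Sigma$ and preserve quasi-isomorphisms. There are natural inclusions $\BB^\sG_a\subseteq\BB^{\sG'}_{a'}$ for $\sG\subseteq\sG'$ and $a\leq a'$.
\item[(B2)] For $a\geq1$, the quotient $\BB^\sG_aF/\BB^\sG_{a-1}F$ is a sum of modules $V\otimes\ca(-,G)$, with $V$ a complex of vector spaces and $G\in\sG$. So it is isomorphic in $\cd(\ca)$ to a coproduct of shifts of objects of $\sG$.
\item[(B3)] For $G\in\sG$, the complex $(\BB^\sG F)(G)$ has the contracting homotopy $h(x)=\pm x\otimes\id_G$. It is natural in $F$ and raises the bar degree by one.
\end{itemize}

\begin{lemma}\label{lem:step}
Let $F_1,\ldots,F_t$ be dg submodules of $F$, and let $a_1,\ldots,a_t\geq0$. Then the inclusion
\[
\sum_{j=1}^t\BB^\sG_{a_j}F_j\ \subseteq\ \sum_{j=1}^t\BB^\sG_{a_j+1}F_j
\]
of dg submodules of $\BB^\sG F$ is a $\sG$-ghost.
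\end{lemma}
\begin{proof}
Evaluate at $G\in\sG$. By (B3), $h$ maps the left-hand side into the right-hand side, and every cocycle $z$ is the coboundary of $h(z)$.
\end{proof}

\subsection{Approximating classes}

\begin{definition}\label{defn:approximating}
A class $\cg=\gen{\cg}_1$ of objects of $\ct$ is \emph{approximating} if for all $G\in\cg$ and $Y\in\ct$ there is a morphism $G'\to Y$, with $G'\in\cg$, through which every morphism $\Sigma^iG\to Y$ ($i\in\mathbb Z$) factors.
\end{definition}

This is weaker than contravariant finiteness, because $G'$ may depend on $G$. The extra freedom is needed for singular varieties.

\begin{example}\label{ex:fg}
Consider the following condition on $\ct$.
\begin{itemize}
\item[(FG)] For all $G,Y\in\ct$, the module $\bigoplus_i\Hom(G,\Sigma^iY)$ is finitely generated over the ring $\bigoplus_i\Hom(G,\Sigma^iG)$.
\end{itemize}
Under (FG) every class $\gen{G}_1$ is approximating: take the morphism $G'\to Y$ given by finitely many homogeneous generators. The condition holds if $\ct$ is \emph{Ext-finite}, that is, if all these modules are finite-dimensional. It also holds if $\ct$ is Hom-finite and $\Sigma^2\cong\id$.
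\end{example}

The proof of the next lemma is the usual comparison of two Adams resolutions, as in \cite{Christensen98}.

\begin{lemma}\label{lem:compact}
Let $\cg$ be an approximating class and $\sG$ a finite subset of $\cg$. Let $H\in\ca$ and $N\geq0$. There is a finite set $\sG'$ with $\sG\subseteq\sG'\subseteq\cg$ such that, for every $0\leq a\leq N$, the inclusion $\BB^\sG_aH\to\BB^{\sG'}_{a+1}H$ factors through $\ct$.
\end{lemma}
\begin{proof}
Put $H_0=H$. Applying Definition~\ref{defn:approximating} repeatedly to the direct sum of the objects of $\sG$, we obtain triangles
\[
G'_a\longrightarrow H_{a-1}\xrightarrow{\ u_a\ }H_a\longrightarrow\Sigma G'_a\qquad(1\leq a\leq N)
\]
in $\ct$, where $G'_a\in\cg$ and $u_a$ is a $\sG$-ghost. Let $\sG'=\sG\cup\{G'_1,\ldots,G'_N\}$. Write $B_a=\BB^\sG_aH$ and $B'_a=\BB^{\sG'}_aH$, and denote the inclusions by
\[
i_a\colon B_{a-1}\to B_a,\qquad i'_a\colon B'_{a-1}\to B'_a,\qquad\kappa_a\colon B_a\to B'_a.
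\]
By Lemma~\ref{lem:step}, each $i'_a$ is a $\sG'$-ghost.

Starting from $\varphi_0=\psi_0=\id_H$, choose inductively $\varphi_a\colon B_a\to H_a$ and $\psi_a\colon H_a\to B'_a$ in $\cd(\ca)$ with
\[
\varphi_ai_a=u_a\varphi_{a-1},\qquad\psi_au_a=i'_a\psi_{a-1}.
\]
The first exists because the $\sG$-ghost $u_a\varphi_{a-1}$ annihilates $\Sigma^{-1}(B_a/B_{a-1})\to B_{a-1}$, by (B2). The second exists because the $\sG'$-ghost $i'_a\psi_{a-1}$ annihilates $G'_a\to H_{a-1}$.

Put $\delta_a=\kappa_a-\psi_a\varphi_a$. Then $\delta_0=0$ and $\delta_ai_a=i'_a\delta_{a-1}$. If $i'_a\delta_{a-1}=0$, then $\delta_a$ factors through $B_a/B_{a-1}$, so $i'_{a+1}\delta_a=0$ by (B2). By induction, $i'_{a+1}\delta_a=0$ for all $a\leq N$. Hence $i'_{a+1}\kappa_a=i'_{a+1}\psi_a\varphi_a$ factors through $H_a$.
\end{proof}

\section{Slow generation excludes gaps}\label{s:nogaps}

Let $\ct=H^0(\ca)$ be an algebraic triangulated category of finite Rouquier dimension. The following theorem is the general principle announced in the introduction.

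\begin{theorem}\label{thm:no-gaps}
Let $s\geq\dim\ct$ be an integer. Assume that there is an approximating class $\cg$ with $\thick(\cg)=\ct$ and $\gen{\cg}_{3s(s+1)}\neq\ct$. Then $s\in\OSpec\ct$.
\end{theorem}

\begin{corollary}\label{cor:ext-finite}
Assume that $\ct$ satisfies {\rm(FG)}, for example that it is Ext-finite. If $t\in\OSpec\ct$, then $\OSpec\ct$ contains every integer $s\geq\dim\ct$ with $3s(s+1)\leq t$. In particular, $\OSpec\ct$ is either finite or equal to $\{\dim\ct,\dim\ct+1,\ldots\}$.
\end{corollary}
\begin{proof}
Take $\cg=\gen{G}_1$, where $G$ has generation time $t$, and use Example~\ref{ex:fg}.
\end{proof}

The theorem is deduced in Section~\ref{ss:proof} from two propositions. The first says that a certain truncation of the bar resolution remembers the object. The second reorders this truncation.

\subsection{A staircase truncation remembers the object}

If an $s$-filtered dg module has layers in $\gen{\sG}_q$, then by the ghost lemma it is a summand of its bar resolution truncated after $qs$ terms. The point of the next result is that only the first layer needs to be resolved that far.

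\begin{proposition}\label{prop:staircase}
Let $\sG$ be a finite set of objects of $\ca$, and let $F$ be an $s$-filtered dg module with layers in $\gen{\sG}_q$. Then the inclusion
\[
F\longrightarrow\sum_{j=1}^s\BB^\sG_{q(s+1-j)}F_j
\]
is zero in $\cd(\ca)$.
\end{proposition}
\begin{proof}
For $0\leq t\leq s$ and $0\leq c\leq q$ put
\[
V(t,c)=\sum_{j=1}^t\BB^\sG_{q(t-j)+c}F_j.
\]
Then $V(t,0)=V(t-1,q)+F_t$ for $t\geq1$. We show by induction on $t$ that the inclusion $F_t\to V(t,q)$ is zero in $\cd(\ca)$. This is trivial for $t=0$, and for $t=s$ it is the assertion.

Let $t\geq1$. The restriction of $F_t\to V(t,0)$ to $F_{t-1}$ factors through the inclusion $F_{t-1}\to V(t-1,q)$, so it is zero in $\cd(\ca)$. Hence $F_t\to V(t,0)$ factors in $\cd(\ca)$ through $F_t/F_{t-1}\in\gen{\sG}_q$. By Lemma~\ref{lem:step}, the inclusion $V(t,0)\to V(t,q)$ is a composite of $q$ $\sG$-ghosts. Lemma~\ref{lem:ghost} completes the induction.
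\end{proof}

\subsection{One more cone allows a simpler generator}

\begin{proposition}\label{prop:trade}
Let $\cg$ be an approximating class, let $s\geq1$ and $q\geq3(s+1)$, and let $H\in\gen{\cg}_q$. Then there is an object $H'\in\gen{\cg}_{q-1}$ such that $\gen{H}_s\subseteq\gen{H'}_{s+1}$.
\end{proposition}
\begin{proof}
Choose a finite set $\sG_0\subseteq\cg$ with $H\in\gen{\sG_0}_q$. Apply Lemma~\ref{lem:compact} repeatedly, with $N=(q-1)(s+1)$, to obtain finite subsets $\sG_0\subseteq\sG_1\subseteq\cdots\subseteq\sG_{2s+2}$ of $\cg$. For $0\leq e\leq2s+2$ put
\[
a^e_0=0,\qquad a^e_i=(q-1)i-(2s+2)+e\quad(1\leq i\leq s+1).
\]
The assumption $q\geq3(s+1)$ gives
\begin{align}
&0<a^e_i-a^e_{i-1}\leq q-1&&(1\leq i\leq s+1),\label{eq:short}\\
&a^0_{u+1}-qu=q-(u+1)-(2s+2)\geq0&&(1\leq u\leq s).\label{eq:long}
\end{align}
Define functors on dg modules by
\[
T^e_i=\BB^{\sG_e}_{a^e_i}\quad(0\leq i\leq s+1),\qquad
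\Phi^e_i=T^e_i/T^e_{i-1}\quad(1\leq i\leq s+1).
\]
By (B1) they induce additive endofunctors of $\cd(\ca)$, and there are natural transformations $T^e_i\to T^{e+1}_i$ and $\Phi^e_i\to\Phi^{e+1}_i$ compatible with $\Sigma$.

\smallskip
\noindent{\bf Step 1:} \emph{The construction of $H'$.}
Each map $T^e_iH\to T^{e+1}_iH$ factors through $\ct$. For $i\geq1$ this holds by the choice of $\sG_{e+1}$, and for $i=0$ the map is $\id_H$. For $e\leq 2s$, apply Lemma~\ref{lem:factor} to $\Phi^e_iH\to\Phi^{e+1}_iH\to\Phi^{e+2}_iH$ and the triangle
\[
T^{e+1}_iH\longrightarrow\Phi^{e+1}_iH\longrightarrow\Sigma T^{e+1}_{i-1}H\longrightarrow\Sigma T^{e+1}_iH.
\]
The two composites in that lemma factor through the maps $T^{e+1}_iH\to T^{e+2}_iH$ and $\Sigma T^e_{i-1}H\to\Sigma T^{e+1}_{i-1}H$, respectively. Therefore $\Phi^e_iH\to\Phi^{e+2}_iH$ factors through $\ct$. By (B2), \eqref{eq:short} and Lemma~\ref{lem:filtered}(a), it factors through an object $C^e_i\in\gen{\cg}_{q-1}$. Put
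\[
H'=\bigoplus_{e=0}^{2s}\ \bigoplus_{i=1}^{s+1}C^e_i\ \in\gen{\cg}_{q-1}.
\]
By naturality, for every $Q\in\gen{H}_1$ the map $\Phi^e_iQ\to\Phi^{e+2}_iQ$ factors through $\gen{H'}_1$.

\smallskip
\noindent{\bf Step 2:} \emph{Reordering the double filtration.}
Every object of $\gen{H}_s$ is a summand of an $s$-filtered dg module $F$ as in Section~\ref{ss:dg}, with layers $Q_1,\ldots,Q_s\in\gen{H}_1$. It suffices to prove that $F\in\gen{H'}_{s+1}$. For $0\leq l\leq s+1$ put
\[
W^e_l=F+\sum_{i+j\leq l+1}T^e_iF_j\ \subseteq\ \BB^{\sG_e}F,
\]
where $1\leq i\leq s+1$ and $1\leq j\leq s$. In particular $W^e_0=F$.

As a graded module, $T^e_{s+1}F/F$ is the direct sum of the blocks $\Phi^e_iQ_j$, and $W^e_l/F$ is the sum of the blocks with $i+j\leq l+1$. The differential maps the block $(i,j)$ into the sum of the blocks $(i',j')$ with $i'\leq i$ and $j'\leq j$. So it has no component between distinct blocks with the same value of $i+j$. We obtain isomorphisms of dg modules
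\[
W^e_l/W^e_{l-1}\ \cong\bigoplus_{i+j=l+1}\Phi^e_iQ_j\qquad(1\leq l\leq s+1),
\]
compatible with the maps which increase $e$.

Thus $\overline W^e=W^e_{s+1}/F$ is $(s+1)$-filtered. By Step 1, each of the $s+1$ maps
\[
\overline W^0\longrightarrow\overline W^2\longrightarrow\cdots\longrightarrow\overline W^{2s+2}
\]
induces maps on layers which factor through $\gen{H'}_1$. By Lemma~\ref{lem:filtered}(b), the composite factors through an object $C\in\gen{H'}_{s+1}$.

\smallskip
\noindent{\bf Step 3:} \emph{Recovering $F$.}
The layers of $F$ lie in $\gen{\sG_0}_q$. By \eqref{eq:long} with $u=s+1-j$, we have
\[
\BB^{\sG_0}_{q(s+1-j)}F_j\subseteq T^0_{s+2-j}F_j\subseteq W^0_{s+1}\qquad(1\leq j\leq s).
\]
So the inclusion $F\to W^0_{s+1}$ is zero in $\cd(\ca)$ by Proposition~\ref{prop:staircase}. Hence the connecting morphism $\overline W^0\to\Sigma F$ is a split epimorphism. It equals the composite $\overline W^0\to\overline W^{2s+2}\to\Sigma F$, which factors through $C$. Therefore $\Sigma F$ is a direct summand of $C$, and $F\in\gen{H'}_{s+1}$.
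\end{proof}

\subsection{Generators with prescribed generation time}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{thm:no-gaps}]
We may assume that $s>\dim\ct$. Then there are objects $H$ with $\gen{H}_s=\ct$, and each of them lies in some $\gen{\cg}_q$. Choose such a pair $(H,q)$ with $q$ minimal. We have $\ct=\gen{\cg}_{qs}$, so $qs>3s(s+1)$.

By Proposition~\ref{prop:trade} there is $H'\in\gen{\cg}_{q-1}$ with $\gen{H'}_{s+1}=\ct$. The minimality of $q$ implies that $\gen{H'}_s\neq\ct$. Thus $H'$ has generation time exactly $s$.
\end{proof}

\begin{remark}
The quadratic order of the bound in Corollary~\ref{cor:ext-finite} is optimal. In characteristic zero, the singularity category of $k[x]/(x^{2N})$ satisfies (FG) and has spectrum $\{\lceil N/j\rceil-1\mid j\geq1\}$ by \cite[Theorem 1.9]{BFK12}. This set contains $0$ and $N-1$, but it has at most $2\sqrt N+1$ elements.
\end{remark}

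\section{Orlov spectra of projective varieties}\label{s:varieties}

We now apply Theorem~\ref{thm:no-gaps} to the opposite of $\cd^b(X)$ and obtain the results stated in the introduction.

\begin{theorem}\label{thm:varieties}
Let $X$ be a projective variety whose singular locus has codimension at least $2$. Assume that $\dim X\geq2$ or that $X$ is a curve of genus at least $2$. Then
\[
\OSpec\cd^b(X)=\{d,d+1,d+2,\ldots\},\qquad\text{where }d=\dim\cd^b(X).
\]
\end{theorem}

For example, the spectrum of a smooth projective curve of genus at least $2$ is the set of all positive integers, since $d=1$ by \cite[Theorem 6]{Orlov09}.

\begin{corollary}\label{cor:interval}
Assume that $k$ has characteristic zero. For every normal projective variety $X$, the set $\OSpec\cd^b(X)$ is an interval of integers.
\end{corollary}
\begin{proof}
Theorem~\ref{thm:varieties} leaves out the point, the projective line and elliptic curves. The spectrum of a point is $\{0\}$. The other two are $\{1,2\}$ and $\{1,2,3,4\}$, by \cite[Proposition 15]{Orlov09} and \cite[Theorem 1.22]{BFK12}. The characteristic is used only in the last reference.
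\end{proof}

From now on $X$ is as in Theorem~\ref{thm:varieties}, with a very ample line bundle $\co(1)$. Let $Z$ be its singular locus and $U=X\setminus Z$. Let $\cd^b_Z(X)$ be the full subcategory of complexes whose cohomology is supported on $Z$. We will use Orlov's result \cite[Theorem 4]{Orlov09} that any $\dim X+1$ consecutive powers of a very ample line bundle generate the perfect complexes as a thick subcategory.

\subsection{Approximating classes on singular varieties}

The next result is trivial for smooth $X$. The idea of passing to the singular locus by Koszul objects is familiar from work on singularity categories, see for instance \cite{Orlov11} and \cite[Section 4]{BFK12}.

\begin{proposition}\label{prop:singular}
Let $G\in\cd^b(X)$ be such that $\thick(G)$ contains all perfect complexes, and put $\cg=\gen{\{G\}\cup\cd^b_Z(X)}_1$. Then $\thick(\cg)=\cd^b(X)$, and $\cg$ is an approximating class in $\cd^b(X)^{\mathrm{op}}$.
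\end{proposition}
\begin{proof}
Let $Y\in\cd^b(X)$, and choose a bounded above resolution of $Y$ by vector bundles. Denote its brutal truncation in degrees $\geq l$ by $\beta_{\geq l}(Y)$. This is a perfect complex. For $l\ll0$, its truncation triangle for the standard $t$-structure has the form
\[
\Sigma^{-l}M\longrightarrow\beta_{\geq l}(Y)\longrightarrow Y\xrightarrow{\ w\ }\Sigma^{1-l}M
\]
with $M$ a coherent sheaf, exactly as in the proof of \cite[Proposition 4.7]{YY18}.

Let $f$ be a section of $\co(m)$, $m\geq1$, which vanishes on $Z$. The open set $X_f$ is affine and regular, so its coordinate ring has global dimension at most $\dim X$. Hence we may fix $l\ll0$ such that $w|_{X_f}=0$. For $Y'\in\cd^b(X)$ we have
\[
\Hom(Y|_{X_f},Y'|_{X_f})=\varinjlim_n\Hom(Y(-nm),Y'),
\]
with transition maps given by $f$. So for some $n\geq1$ the morphism $f^n\colon Y(-nm)\to Y$ is annihilated by $w$, and it factors through $\beta_{\geq l}(Y)$. The cone $Y\to Y_1$ of $f^n$ has the following properties.
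\begin{itemize}
\item[(1)] The support of $Y_1$ is contained both in the support of $Y$ and in the zero set of $f$.
\item[(2)] The object $Y$ is a summand of an object of $\beta_{\geq l}(Y)\ast Y_1$. This is Lemma~\ref{lem:factor} applied to $\id_Y\circ\id_Y$.
\item[(3)] Given $E\in\cd^b(X)$, for all but finitely many $i$ every morphism $Y\to\Sigma^iE$ factors through $Y\to Y_1$. Indeed, $\Hom(\beta_{\geq l}(Y),\Sigma^iE)=0$ for all but finitely many $i$.
\end{itemize}

Repeat this construction successively for finitely many sections whose common zero set is $Z$. By (1) we obtain a morphism $Y\to K$ with $K\in\cd^b_Z(X)$. By (2), $Y$ lies in the thick subcategory generated by $K$ and the perfect complexes, and so in $\thick(\cg)$.

Let $E\in\cg$. By (3) there is a finite set $I\subseteq\mathbb Z$ such that for $i\notin I$ every morphism $Y\to\Sigma^iE$ factors through $Y\to K$. As $X$ is projective, the spaces $\Hom(Y,\Sigma^iE)$ have finite dimensions $n_i$. Choosing bases gives a morphism
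\[
Y\longrightarrow K\oplus\bigoplus_{i\in I}(\Sigma^iE)^{n_i}.
\]
Its target is in $\cg$, and every morphism from $Y$ to a shift of $E$ factors through it.
\end{proof}

\subsection{Chains of extensions generate slowly}

Let $\ch$ be an abelian $k$-category. A \emph{semibrick} is a family of objects with endomorphism ring $k$ and with no non-zero morphisms between distinct members. For a semibrick $K_0,\ldots,K_m$, let $\Filt(K_0,\ldots,K_m)$ be its closure under extensions. By \cite[1.2]{Ringel76}, this subcategory is closed under kernels and cokernels, and it is a length category with simple objects $K_i$.

A \emph{chain} consists of a semibrick $K_0,\ldots,K_m$ and, for each $1\leq i\leq m$, a non-split exact sequence
\[
0\longrightarrow K_a\longrightarrow L_i\longrightarrow K_b\longrightarrow0,\qquad\{a,b\}=\{i-1,i\},\quad a\text{ even}.
\]
In $\Filt(K_0,\ldots,K_m)$ the object $L_i$ has socle $K_a$ and top $K_b$. Therefore
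\begin{equation}\label{eq:parity}
\Hom(K_j,L_i)=0\ \text{ for $j$ odd},\qquad\Hom(L_i,K_j)=0\ \text{ for $j$ even}.
\end{equation}
So a non-zero morphism $L_i\to L_{i'}$ cannot have simple image, and is an isomorphism. It follows that $L_1,\ldots,L_m$ is a semibrick.

Let $n$ be even, with $2\leq n\leq m$. A finite semibrick $\cR$ is \emph{$n$-orthogonal} to the chain if there are no non-zero morphisms, in either direction, between its members and the objects $L_1,\ldots,L_m,K_0,\ldots,K_{n-1}$. In this situation we put
\begin{equation}\label{eq:G}
G=K_0\oplus\bigoplus_{i=1}^mL_i\oplus\bigoplus_{R\in\cR}R.
\end{equation}
By induction on $i$, every $K_i$ lies in $\thick(G)$.

\begin{lemma}\label{lem:slow}
The object $K_{n-1}$ does not belong to $\gen{G}_{n-1}$ in $\cd^b(\ch)$.
\end{lemma}
\begin{proof}
For $0\leq t\leq n-1$, let $\cb_t$ be the class of objects $A\oplus A'$, where $A\in\Filt(K_0,\ldots,K_t)$ and $A'$ is a finite direct sum of members of the semibrick $\{L_1,\ldots,L_m\}\cup\cR$.

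Let $t\leq n-2$. We claim that a complex with terms in $\cb_t$ has cohomology in $\cb_{t+1}$. In each term, move the copies of $L_1,\ldots,L_{t+1}$ from $A'$ to $A$. There are no non-zero morphisms, in either direction, between the objects $K_0,\ldots,K_t,L_1,\ldots,L_{t+1}$ and the members of $\{L_{t+2},\ldots,L_m\}\cup\cR$. So the complex splits into two summands. The first has its terms, and hence its cohomology, in $\Filt(K_0,\ldots,K_{t+1})$. The terms of the second are direct sums of members of a semibrick, and its differentials are scalar matrices, so its cohomology objects are again such sums. This proves the claim.

Now let $Y\in Q_1\ast\cdots\ast Q_{n-1}$ with $Q_j\in\gen{G}_1$. The tower of triangles defining $Y$ gives a spectral sequence in $\ch$ which converges to $H^*(Y)$. Its first page has the $n-1$ columns $H^*(Q_j)$. The terms of this page are summands of finite sums of copies of $G$, so they lie in $\cb_0$ by the Krull--Schmidt theorem. By the claim, the terms of $E_{n-1}=E_\infty$ lie in $\cb_{n-2}$.

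Since $n-1$ is odd, \eqref{eq:parity} and $n$-orthogonality give $\Hom(K_{n-1},\cb_{n-2})=0$. Hence $\Hom(K_{n-1},H^0(Y))=0$, and $K_{n-1}$ is not a summand of $Y$.
\end{proof}

\subsection{Chains of sheaves}

It remains to find chains on $X$ to which Lemma~\ref{lem:slow} applies.

\begin{proposition}\label{prop:sheaves}
For every even $n\geq2$ there are coherent sheaves $G$ and $K$ on $X$ such that $\thick(G)$ contains all perfect complexes and $K|_U\notin\gen{G|_U}_{n-1}$ in $\cd^b(U)$.
\end{proposition}
\begin{proof}
We construct sheaves $K_i$, extensions $L_i$ and a set of sheaves $\cR$ on $X$ whose restrictions to $U$ form a chain and an $n$-orthogonal semibrick. We define $G$ by \eqref{eq:G} and take $K=K_{n-1}$. The second assertion then follows from Lemma~\ref{lem:slow}, and the first is checked in each case.

\smallskip
\noindent{\bf Case 1:} \emph{$X$ is a curve of genus $g\geq2$.}
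Here $U=X$. Fix a closed point $p$ and put $m=n+2$. The line bundles $M$ of degree $0$ with $H^0(M(p))\neq0$ form a curve in the $g$-dimensional Jacobian. So we can choose line bundles $K_0,\ldots,K_m$ of degree $0$, one after another, such that
\begin{equation}\label{eq:general}
\Hom(K_i,K_j(p))=0\qquad(i\neq j).
\end{equation}
They form a semibrick, and $\dim\Ext^1(K_i,K_j)=g-1>0$ for $i\neq j$. Hence they can be completed to a chain.

Let $R$ be the fibre product of surjections $K_n(p)\to\co_p$ and $K_{n+2}(p)\to\co_p$. For $\{a,b\}=\{n,n+2\}$ there are exact sequences
\[
0\to K_a\to R\to K_b(p)\to0,\qquad 0\to K_n\oplus K_{n+2}\to R\to\co_p\to0.
\]
We check that $\cR=\{R\}$ is an $n$-orthogonal semibrick.
\begin{itemize}
\item[$\cdot$] Given $i$, choose $a\neq i$. A morphism $R\to K_i$ vanishes on $K_a$, so it factors through $K_b(p)$ and is zero for degree reasons. Thus $\Hom(R,K_i)=0$ and $\Hom(R,L_i)=0$ for all $i$.
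\item[$\cdot$] For $i<n$ we have $\Hom(K_i,R)=0$ by \eqref{eq:general}.
\item[$\cdot$] Given $i$, choose $b$ such that $K_b$ is not a factor of $L_i$. By \eqref{eq:general}, a morphism $L_i\to R$ has image in $K_a$. So it is zero by \eqref{eq:parity}.
\item[$\cdot$] An endomorphism $\varphi$ of $R$ preserves $K_n$ and $K_{n+2}$ by \eqref{eq:general}, and so induces a scalar $\lambda$ on $\co_p$. Then $\varphi-\lambda$ has image in $K_n\oplus K_{n+2}$, and is zero by the first point.
\end{itemize}
The category $\thick(G)$ contains $K_n$ and $\co_p$, and hence $K_n(jp)$ for all $j\in\mathbb Z$. A multiple of $p$ is very ample, so these sheaves generate the perfect complexes.

\smallskip
\noindent{\bf Case 2:} \emph{$r=\dim X\geq2$.}
We use the following fact, which is proved by passing to the normalisation.
\begin{itemize}
\item[($\dagger$)] A rational function on a projective variety is constant if it is integral over the local rings of all points outside a closed subset of codimension at least $2$.
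\end{itemize}
Recall also that a rational function which maps a non-zero ideal of a local ring of the variety into itself is integral over that ring.

By Bertini's theorem there are integral Cartier divisors $D_j\in|\co(j+1)|$, for $0\leq j\leq r$, which contain no irreducible component of $Z$. They are pairwise distinct, and $D_j\cap Z$ is empty or has codimension at least $2$ in $D_j$. Put $m=n+2r$. Choose $2(m+1)$ distinct closed points $p_i,p'_i\in U$ ($0\leq i\leq m$) such that the chosen points on $D_j$ are exactly $p_{n+2j}$ and $p'_{n+2j}$.

Let $K_i$ be the ideal sheaf of $\{p_i,p'_i\}$. For $\{a,b\}=\{i-1,i\}$ with $a$ even, put
\[
L_i=\{(u,v)\in\co_X\oplus K_b\mid u(p_a)=0,\ u(p'_a)=v(p'_a)\}.
\]
The second projection gives an exact sequence $0\to K_a\to L_i\to K_b\to0$. Finally, let $\cR=\{R_0,\ldots,R_r\}$, where
\[
R_j=K_{n+2j}/\co_X(-D_j)
\]
is the ideal sheaf of $\{p_{n+2j},p'_{n+2j}\}$ in $\co_{D_j}$. Then $\thick(G)$ contains all $K_i$ and $R_j$. So it contains $\co(-1),\ldots,\co(-r-1)$, and hence all perfect complexes.

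In the rest of the proof all morphisms are taken over $U$. By ($\dagger$), every morphism $K_i\to\co_U$ is a scalar multiple of the inclusion. Hence the $K_i$ form a semibrick. A splitting of $L_i\to K_b$ would have the form $v\mapsto(\lambda v,v)$ with $\lambda\in k$. The conditions at $p_a$ and $p'_a$ would give $\lambda=0$ and $\lambda=1$. So we have a chain.

The sheaf $R_j$ is torsion-free of rank one on $D_j$. By ($\dagger$) its endomorphisms are scalars. There are no non-zero morphisms $R_j\to R_{j'}$ for $j\neq j'$, because the image would be supported on $D_j\cap D_{j'}$. Thus $\cR$ is a semibrick. The sheaves $K_i$ and $L_i$ are torsion-free on $U$, so they receive no non-zero morphism from $R_j$.

Fix $j$ and put $a=n+2j$. For $i\neq a$ we have $K_i=\co_X$ near $D_j$, so $\Hom(K_i,R_j)=H^0(U,R_j)=0$ by ($\dagger$). This also gives $\Hom(L_i,R_j)=0$ unless $K_a$ is a factor of $L_i$.

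In the remaining case, $L_i=\co_X^2$ at all points of $D_j$ other than $p_a$ and $p'_a$. A morphism $L_i\to R_j$ therefore has the form $(u,v)\mapsto\alpha u+\gamma v$, where $\alpha$ and $\gamma$ are rational functions on $D_j$, regular on $(D_j\cap U)\setminus\{p_a,p'_a\}$. The stalks of $L_i$ at the two exceptional points are
\[
\mathfrak m_{p_a}\cdot(1,0)\oplus\co_{X,p_a}\cdot(0,1)\qquad\text{and}\qquad
\mathfrak m_{p'_a}\cdot(1,0)\oplus\co_{X,p'_a}\cdot(1,1).
\]
So $\alpha$ preserves the maximal ideals of $D_j$ at both points, $\gamma$ lies in the maximal ideal at $p_a$, and $\alpha+\gamma$ lies in the maximal ideal at $p'_a$. By ($\dagger$), first $\alpha$ and then $\gamma$ is constant. Hence $\gamma=0$ and $\alpha+\gamma=0$, and the morphism is zero. This shows that $\cR$ is $n$-orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varieties}]
Let $s\geq d$, and choose an even integer $n>3s(s+1)$. Take $G$ and $K$ as in Proposition~\ref{prop:sheaves} and put $\cg=\gen{\{G\}\cup\cd^b_Z(X)}_1$. By Proposition~\ref{prop:singular}, $\cg$ is an approximating class in $\cd^b(X)^{\mathrm{op}}$ and $\thick(\cg)=\cd^b(X)$.

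Restriction to $U$ maps $\gen{\cg}_{n-1}$ into $\gen{G|_U}_{n-1}$. Hence $K\notin\gen{\cg}_{n-1}$, and so $\gen{\cg}_{3s(s+1)}\neq\cd^b(X)$. Theorem~\ref{thm:no-gaps} shows that $s$ belongs to $\OSpec\cd^b(X)^{\mathrm{op}}=\OSpec\cd^b(X)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFK12}
M.~Ballard, D.~Favero and L.~Katzarkov, \emph{Orlov spectra: bounds and gaps}, Invent. Math. \textbf{189} (2012), 359--430. Statements are numbered as in arXiv:1012.0864.

\bibitem{BV03}
A.~Bondal and M.~Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. \textbf{3} (2003), 1--36.

\bibitem{Christensen98}
J.~D.~Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. \textbf{136} (1998), 284--339.

\bibitem{IKP14}
A.~Iliev, L.~Katzarkov and V.~Przyjalkowski, \emph{Double solids, categories and non-rationality}, arXiv:1102.2130.

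\bibitem{KK13}
L.~Katzarkov and G.~Kerr, \emph{Orlov spectra as a filtered cohomology theory}, arXiv:1210.1694.

\bibitem{Keller06}
B.~Keller, \emph{On differential graded categories}, International Congress of Mathematicians, Vol.~II, Eur. Math. Soc., Z\"urich, 2006, 151--190.

\bibitem{Neeman01}
A.~Neeman, \emph{Triangulated categories}, Ann. of Math. Stud. \textbf{148}, Princeton University Press, 2001.

\bibitem{Orlov09}
D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009), 153--159. Statements are numbered as in arXiv:0804.1163.

\bibitem{Orlov11}
D.~Orlov, \emph{Formal completions and idempotent completions of triangulated categories of singularities}, Adv. Math. \textbf{226} (2011), 206--217.

\bibitem{Ringel76}
C.~M.~Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra \textbf{41} (1976), 269--302.

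\bibitem{Rouquier08}
R.~Rouquier, \emph{Dimensions of triangulated categories}, J. K-Theory \textbf{1} (2008), 193--256.

\bibitem{YY18}
L.~Yao and D.~Yang, \emph{The equivalence of two discretenesses of triangulated categories}, arXiv preprint, November 2018.

\end{thebibliography}

\end{document}
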